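\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ran}{ran}
\title[Hilbert--Schmidt perturbations of hyponormal operators]
{Invariant subspaces for Hilbert--Schmidt\protect\\ perturbations of hyponormal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every Hilbert--Schmidt perturbation of a nonnormal hyponormal operator has a nontrivial invariant subspace. For a normal operator $N$ and a Hilbert--Schmidt operator $K$, the same holds for $N+\lambda K$ whenever $\lambda$ lies outside a set of logarithmic capacity zero. Furthermore, if an operator has trace-class self-commutator and nonzero principal function, then each of its Hilbert--Schmidt perturbations has a nontrivial hyperinvariant subspace.
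\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $H$ is a complex Hilbert space of countably infinite dimension, and $S_p(H)$ is the Schatten class with norm $\|\cdot\|_p$. A bounded operator on $H$ is \emph{intransitive} if it has a closed invariant subspace other than $\{0\}$ and $H$. Operators without this property are now known to exist \cite{Claude,Tao}, so it is natural to ask how far from the normal operators they must lie. Recall that $S$ is \emph{hyponormal} if $[S^*,S]=S^*S-SS^*\ge0$.

\begin{Problem}\label{intro:problem}
If $S$ is hyponormal and $K\in S_2(H)$, is $S+K$ intransitive?
\end{Problem}

For $K=0$, Brown settled the subnormal case \cite{Brown1978} and the case of thick spectrum \cite{Brown1987}. Guo, Jiang, Wang and Zhu \cite{GJWZ} proved that $S+K$ is intransitive if $S$ is subnormal and $K\in S_1(H)$, which answered questions of Halmos and Pearcy. Ji, Jiang and Wang \cite{JJW} extended this to operators $T$ for which a holomorphic function $f(T)$ has that form, and derived a criterion for Hilbert--Schmidt perturbations. Aznay, Chabbabi and Zariouh \cite{ACZ} then proved that every paranormal operator is intransitive. Here $A$ is \emph{paranormal} if $\|Ax\|^2\le\|A^2x\|\|x\|$ for all $x$, so their theorem contains the case $K=0$ of Problem~\ref{intro:problem}.

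Our first result deals with arbitrary Hilbert--Schmidt perturbations. A closed subspace is \emph{hyperinvariant} for $T$ if it is invariant under the commutant $\{T\}'$, and is a \emph{half-space} if its dimension and codimension are infinite.

\begin{theorem}\label{main:invariant}
Let $S$ be hyponormal and let $K\in S_2(H)$.
\begin{enumerate}
\item If $S$ is not normal, then $S+K$ is intransitive.
\item If $S$ is normal, there is a Borel set $\mathcal P\subset\C$ of logarithmic capacity zero such that $S+\lambda K$ is intransitive for all $\lambda\notin\mathcal P$. If the essential spectrum $\sigma_{\mathrm e}(S)$ has at least two points, these operators have hyperinvariant half-spaces.
\end{enumerate}
\end{theorem}

Part (1) comes from a theorem which needs no positivity and yields hyperinvariant subspaces. Call $S$ \emph{almost normal} if $[S^*,S]\in S_1(H)$, and let $m_2$ be area measure. By the theorems of Helton--Howe \cite{HH} and Carey--Pincus \cite{CP77}, such an operator has a \emph{principal function}. This is the real, compactly supported $g_S\in L^1(m_2)$ for which
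\begin{equation}\label{intro:trace}
\tr[p(S,S^*),q(S,S^*)]=\frac1\pi\int_\C(\bar\partial p\,\partial q-\partial p\,\bar\partial q)\,g_S\,dm_2
\end{equation}
for all polynomials $p,q$ in $z,\bar z$, with the factors $S,S^*$ taken in any order. In particular, $\int g_S\,dm_2=\pi\tr[S^*,S]$.

\begin{theorem}\label{main:hyper}
Let $S$ be almost normal with $g_S\ne0$, and let $K\in S_2(H)$. Then $S+K$ has a nontrivial hyperinvariant subspace. This applies whenever $[S^*,S]$ is of trace class and has nonzero trace.
\end{theorem}

Together with the known trace-class theorem for normal operators, this gives a common generalization of the intransitivity theorems of \cite{GJWZ}, \cite{JJW} and \cite{ACZ}.

\begin{corollary}\label{main:para}
Let $f$ be holomorphic and nonconstant on a connected open neighborhood of $\sigma(T)$, and let $f(T)=A+K$. Then $T$ is intransitive if $A$ is paranormal and $K\in S_1(H)$, and also if $A$ is hyponormal, $A$ is not normal, and $K\in S_2(H)$.
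\end{corollary}

The proof of Theorem~\ref{main:hyper} expresses $g_S(z)$ as an average of Fredholm indices which are stable under Hilbert--Schmidt perturbations (Theorem~\ref{ind:formula}). This formula has a second consequence.

\begin{corollary}\label{main:integer}
If $S,S'$ are almost normal and $S\oplus S'$ is a Hilbert--Schmidt perturbation of a normal operator, then $g_S$ is integer-valued almost everywhere.
\end{corollary}

This extends the Carey--Pincus integrality theorem for subnormal operators \cite{CP81}. Since $\frac12\mathbf1_{\mathbb D}$ is the principal function of a hyponormal operator \cite{CP74}, it disproves Voiculescu's conjecture that every almost normal $S$ admits such an $S'$; see \cite{Voi14}.

We do not settle Problem~\ref{intro:problem} completely. For normal $S$ and $K\notin S_1(H)$, we do not know whether $S+\lambda K$ is intransitive at the exceptional values of $\lambda$. Proposition~\ref{ex:local} shows that the local polynomial bounds used in \cite{GJWZ} cannot decide this: they can fail for a perturbation which belongs to $S_p(H)$ for every $p>1$.

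The plan of the proof of Theorem~\ref{main:hyper} is taken from \cite{ACZ}. That paper studies determinants by potential theory in $\mathbb R^4$, forms a Fredholm operator from fractional powers of $|S-z|$, obtains a compact intertwiner, and concludes by random corrections. It treats hyponormal $S$ and special perturbations satisfying $K^*K\le[S^*,S]$. Our additions are the operator $R_z$ in \eqref{pot:R}, which removes both restrictions, the exact value of the index, and the action of the whole commutant on a matrix-valued intertwiner. We prove all of these steps in full.

Section~\ref{sec:potential} contains the potential estimates. In Section~\ref{sec:index} we compute the indices and construct the intertwiner, and in Section~\ref{sec:zeros} we use it to produce a hyperinvariant subspace. Section~\ref{sec:proofs} proves the results stated above and gives the example.

\section{Newtonian potentials and the principal function}\label{sec:potential}

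In this section and the next, $S$ is almost normal, $K\in S_2(H)$ and $T=S+K$. Choose finite-rank operators $K_1=0,K_2,\ldots$ with $\sum n^2\|K-K_n\|_2^2<\infty$. Fix any injective positive $D_0\in S_1(H)$ such that
\begin{equation}\label{pot:D}
D_0\ge n^2\bigl(|K-K_n|^2+|K^*-K_n^*|^2\bigr)\qquad(n\ge1).
\end{equation}
Let $C_\pm=(D_0+[S^*,S]_\pm)^{1/2}$, where the subscripts on the right denote positive and negative parts. Write $Z=S-z$. Since $Z^*Z-ZZ^*=C_+^2-C_-^2$, we can define an injective positive operator $R=R_z$ by
\begin{equation}\label{pot:R}
R^2=ZZ^*+C_+^2=Z^*Z+C_-^2.
\end{equation}
This relation has the form of the real equation in the ADHM construction of instantons \cite{ADHM}. For $s>0$ set
\[
F=(R^2+s^2)^{-1},\qquad F_+=(ZZ^*+s^2)^{-1},\qquad F_-=(Z^*Z+s^2)^{-1}.
\]
If $GG^*\le C_+^2$ or $GG^*\le C_-^2$, set
\[
\ell_G(z,s)=-\log\det(I-G^*FG)\ge0.
\]
We call a function $v(z,s)$ a \emph{potential of mass} $M$ if there is a positive measure $\mu$ on $\C^2$ of total mass $M$ such that
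\[
v(z,|w|)=\int_{\C^2}\frac{d\mu(\zeta,\omega)}{|z-\zeta|^2+|w-\omega|^2}\qquad(w\ne0).
\]

\begin{lemma}\label{pot:super}
The function $\ell_G$ is a potential of mass $\|G\|_2^2$. For $h\in H$, the function $\langle Fh,h\rangle$ is a potential of mass $\|h\|^2$.
\end{lemma}

\begin{proof}
Replacing $(S,z)$ by $(S^*,\bar z)$ if necessary, assume $GG^*\le C_+^2$. Put $s=|w|$ and $F'=(R^2+s^2-GG^*)^{-1}$. Then $D=F'-F$ is positive and of trace class. Differentiating the determinant gives $\partial_{\bar z}\ell_G=\tr(DZ)$ and $\partial_{\bar w}\ell_G=-w\tr D$. Also $\partial_zF=FZ^*F$ and $\partial_wF=-\bar wF^2$, and the same formulas hold for $F'$. Thus the Laplacian on $\C^2$ satisfies
\[
\tfrac14\Delta\ell_G=\tr D\bigl[(Z^*F'Z+s^2F-I)+(ZFZ^*+s^2F'-I)\bigr].
\]
By \eqref{pot:R}, $F\le F'\le F_+$ and $F\le F_-$. Since
\[
Z^*F_+Z+s^2F_-=I=ZF_-Z^*+s^2F_+,
\]
both expressions in parentheses are negative semidefinite. Hence $\Delta\ell_G\le0$. For the same reason,
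\[
\tfrac14\Delta F=F(Z^*FZ+ZFZ^*+2s^2F-2I)F\le0.
\]

Let $v$ be either of the two functions, and let $M$ be the asserted mass. The plane $\{w=0\}$ is polar in $\mathbb R^4$, so $v$ extends to a nonnegative superharmonic function on $\mathbb R^4$ \cite[Theorem~5.2.1]{AG}. As $x=(z,w)\to\infty$, we have $|x|^2F\to I$ in norm, and so $|x|^2v(x)\to M$. By the Riesz decomposition, $v(x)=\int|x-x'|^{-2}d\mu(x')$ for a positive measure $\mu$. The mean of $r^2v$ over $|x|=r$ is $\int\min(1,r^2|x'|^{-2})\,d\mu(x')$. Letting $r\to\infty$ gives $\mu(\C^2)=M$.
\end{proof}

From now on $s_n=2^{-n}$ for $n\ge0$.

\begin{lemma}\label{pot:density}
Let $v$ be a potential of mass $M$, with measure $\mu$.
\begin{enumerate}
\item For almost every $z$, the limit $\theta(z)=\lim_{r\to0^+}r^{-2}\mu(B((z,0),r))$ exists, and
\[
v(z,s_{n+1})-v(z,s_n)\longrightarrow\theta(z)\log4.
\]
Moreover, $\int\theta\,dm_2\le\pi M$.
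\item For each disk $U$, we have $\int_Uv(z,s_n)\,dm_2(z)\le c_U(n+1)M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Averaging over $\arg w$ gives $v(z,s)=\int\kappa\,d\mu$, where, by Jensen's inequality,
\[
\kappa=\frac1{2\pi}\int_0^{2\pi}\frac{d\vartheta}{|z-\zeta|^2+|se^{i\vartheta}-\omega|^2}
\ \ge\ \kappa_0:=\frac1{|z-\zeta|^2+s^2+|\omega|^2}.
\]
The mean of $\log|se^{i\vartheta}-\omega|$ is $\log\max(s,|\omega|)$. Therefore
\[
\int_\C(\kappa-\kappa_0)\,dm_2(z)=\pi\log\frac{s^2+|\omega|^2}{\max(s,|\omega|)^2}
\le\pi\frac{\min(s,|\omega|)^2}{\max(s,|\omega|)^2}.
\]
Set $\tilde v=\int\kappa_0\,d\mu\le v$. Summing over $s=s_n$, we obtain
\begin{equation}\label{pot:error}
\int_\C\sum_n(v-\tilde v)(z,s_n)\,dm_2(z)\le3\pi M.
\end{equation}
If $U$ has radius $\rho$, then $\int_U\kappa_0\,dm_2\le\pi\log(1+\rho^2/s^2)$. This proves (2).

The existence of $\theta$ and its integral bound follow by differentiating $\mu$ with respect to area on $\C\times\{0\}$ \cite[Theorem~2.12]{Mattila}. Where $\theta(z)$ is finite, $r^{-2}\mu(B((z,0),r))$ is bounded for $r>0$. By dominated convergence,
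\[
\tilde v(z,s/2)-\tilde v(z,s)
=\int_0^\infty\frac{\mu(B((z,0),s\sqrt x))}{s^2}
\Bigl(\frac1{(x+\frac14)^2}-\frac1{(x+1)^2}\Bigr)dx
\]
tends to $\theta(z)\log4$ as $s\to0^+$. Now (1) follows from \eqref{pot:error}.
\end{proof}

Write $\theta_G$ for the function $\theta$ associated with $\ell_G$.

\begin{lemma}\label{pot:consequences}
The following hold.
\begin{enumerate}
\item Let $0<t<1$ and let $U$ be a disk. Each $h\in H$ lies in $\ran R_z^t$ for almost every $z$, and
$\int_U\|R_z^{-t}h\|^2dm_2(z)\le c_{U,t}\|h\|^2$.
\item $\theta_{C_+}-\theta_{C_-}=g_S$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On a bounded interval of positive $x$, we have $x^{-2t}\le c\sum_ns_n^{2-2t}(x^2+s_n^2)^{-1}$. Apply the spectral theorem to $R_z$, and then Lemma~\ref{pot:density}(2) to $\langle Fh,h\rangle$.

(2) Since $(Z^*Z)^k-(ZZ^*)^k=[(Z^*Z)^{k-1}Z^*,Z]$, formula \eqref{intro:trace} shows that its trace is $\pi^{-1}\int k|\zeta-z|^{2k-2}g_S(\zeta)\,dm_2(\zeta)$. For large $s$, the Neumann series therefore gives
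\[
\frac{\partial(\ell_{C_+}-\ell_{C_-})}{\partial(s^2)}=\tr(F_--F_+)
=-\frac1\pi\int\frac{g_S(\zeta)\,dm_2(\zeta)}{(|\zeta-z|^2+s^2)^2}.
\]
Integrating from infinity, we obtain
\[
(\ell_{C_+}-\ell_{C_-})(z,s)=\frac1\pi\int\frac{g_S(\zeta)\,dm_2(\zeta)}{|\zeta-z|^2+s^2}.
\]
By real analyticity this holds for all $s>0$. Apply Lemma~\ref{pot:density}(1) to the positive and negative parts of $\pi^{-1}g_S\,m_2$, regarded as measures on $\C\times\{0\}$.
\end{proof}

\section{Fredholm indices and compact intertwiners}\label{sec:index}

Fix an orthonormal basis $\{e_j\}_{j\ge1}$ of $H$. Let $Q_j$ be the projection onto $V_j=\{e_1,\ldots,e_j\}^\perp$, with $V_0=H$. Let $(A,C)$ be either $(|Z^*|,C_+)$ or $(|Z|,C_-)$, so that $R^2=A^2+C^2$. Set
\[
\theta_j=\theta_{CQ_j},\qquad a_j=\theta_{j-1}-\theta_j.
\]
We write $a_j^\pm$ when the sign matters. Define equivalent norms on $H$ by
\begin{equation}\label{ind:norm}
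\begin{aligned}
\|b\|_{(n)}^2&=\min_{k\in H}\bigl(\|Ak\|^2+s_n^2\|k\|^2+\|Ck-b\|^2\bigr)\\
&=\langle(I-C(R^2+s_n^2)^{-1}C)b,b\rangle.
\end{aligned}
\end{equation}
They satisfy $\frac12\|b\|_{(n)}\le\|b\|_{(n+1)}\le\|b\|_{(n)}\le\|b\|$.

The restriction of the form \eqref{ind:norm} to $V_j$ has determinant $\exp(-\ell_{CQ_j}(z,s_n))$. Let $d_{j,n}$ be the distance from $e_j$ to $V_j$ in $\|\cdot\|_{(n)}$. By the Schur complement formula, $d_{j,n}^2$ is the quotient of the determinants on $V_{j-1}$ and $V_j$. Hence, for almost every $z$,
\begin{equation}\label{ind:ratio}
d_{j,n+1}/d_{j,n}\longrightarrow2^{-a_j}\qquad(n\to\infty).
\end{equation}
In particular, $0\le a_j\le1$. A positive contraction is bounded below by its determinant. Applying this to the form $\|\cdot\|_{(n+1)}^2$ relative to $\|\cdot\|_{(n)}^2$ on $V_m$ gives, uniformly in $b\in V_m$,
\begin{equation}\label{ind:tail}
\|b\|_{(n+1)}\ge2^{-\theta_m-o(1)}\|b\|_{(n)}\qquad(n\to\infty).
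\end{equation}
The functions $\theta_j\ge0$ decrease, and $\int\theta_j\,dm_2\le\pi\|CQ_j\|_2^2\to0$. Thus, by Lemma~\ref{pot:consequences}(2), almost every $z$ satisfies
\begin{equation}\label{ind:sum}
\theta_j\downarrow0,\qquad \sum_ja_j^\pm<\infty,\qquad \sum_ja_j^+-\sum_ja_j^-=g_S(z).
\end{equation}
Call $z$ \emph{regular} if \eqref{ind:ratio}--\eqref{ind:sum} hold for both signs. The next lemma follows \cite[Lemma~4 and Proposition~5]{ACZ} and also determines the dimension of the kernel.

\begin{lemma}\label{ind:J}
Let $z$ be regular, let $\delta\in(0,1)$ differ from every $a_j$, and put $t=1-\delta$. There is a bounded operator $J$ with $JR^t=A^t$, and
\[
\ran J=(\ker A)^\perp,\qquad \dim\ker J=\#\{j:a_j>\delta\}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the Hilbert space of sequences $(b_n)_{n\ge0}$ in $H$ with $\sum_n4^{n\delta}\|b_n\|_{(n)}^2<\infty$. Let $\tau(b_n)=(b_{n+1})$ and $\nabla=\tau-I$. The subspaces $\mathcal L_j$ of $V_j$-valued sequences are invariant under $\tau$.

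Choose $m$ with $\theta_m<\delta$. By \eqref{ind:tail}, $\tau$ has spectral radius less than one on $\mathcal L_m$, so $\nabla$ is invertible there. By \eqref{ind:ratio}, $\tau$ induces on $\mathcal L_{j-1}/\mathcal L_j$ a backward weighted shift whose weights tend to $2^{a_j-\delta}$. On this quotient $\nabla$ is Fredholm, of index one if $a_j>\delta$ and of index zero otherwise. Hence $\nabla$ is Fredholm on $\mathcal L$, of index $\#\{j:a_j>\delta\}$. Its range contains the finitely supported sequences, so it is onto and $\dim\ker\nabla=\#\{j:a_j>\delta\}$.

Put $\varphi_n(x)=s_n^2x^2/(x^2+s_n^2)$. For a positive operator $X$,
\[
\langle\varphi_n(X)h,h\rangle=\min_k\bigl(\|Xk\|^2+s_n^2\|h-k\|^2\bigr).
\]
For $X=A$ the minimum is attained at $k_n=s_n^2(A^2+s_n^2)^{-1}h$. Substituting $k=k_n-k'$ in the minimum for $X=R$ gives
\[
\langle\varphi_n(R)h,h\rangle=\langle\varphi_n(A)h,h\rangle+\|Ck_n\|_{(n)}^2.
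\]
We have $\sum_n4^{n\delta}\varphi_n(x)\asymp x^{2t}$ on $[0,\|R\|]$. Hence the formulas $JR^th=A^th$ and $\Gamma R^th=(Ck_n)_n$ define bounded operators $J:H\to H$ and $\Gamma:H\to\mathcal L$, and
\begin{equation}\label{ind:equiv}
\|\xi\|\asymp\|J\xi\|+\|\Gamma\xi\|\qquad(\xi\in H).
\end{equation}
By \eqref{ind:norm}, $\|Ck\|_{(n)}^2\le\|Ak\|^2+s_n^2\|k\|^2$ for every $k$. In particular,
\[
\|C(k_{n+1}-k_n)\|_{(n)}^2\le2\langle\varphi_n(A)h,h\rangle+8\langle\varphi_{n+1}(A)h,h\rangle,
\]
and so $\|\nabla\Gamma\xi\|\le c\|J\xi\|$. If $\Pi$ is the finite-rank projection onto $\ker\nabla$, it follows that $\|\xi\|\le c'(\|J\xi\|+\|\Pi\Gamma\xi\|)$. Thus $J$ has closed range, which must be $\overline{\ran A^t}=(\ker A)^\perp$. Also, $\Gamma$ maps $\ker J$ injectively into $\ker\nabla$.

It remains to show that this map is onto. Let $\mathbf b=(b,b,\ldots)\in\ker\nabla$, so that $\varepsilon_N=2^{N\delta}\|b\|_{(N)}$ is square summable. Let $h_N$ attain the minimum defining $\|b\|_{(N)}$. Then
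\[
\|A^th_N\|\le\|Ah_N\|^t\|h_N\|^\delta\le\varepsilon_N.
\]
Form $k_n$ from $h=h_N$. For $n\le N$,
\[
\|Ck_n-b\|_{(n)}\le\|C(h_N-k_n)\|_{(n)}+\|Ch_N-b\|
\le\|Ah_N\|+\|b\|_{(N)}\le2\|b\|_{(N)}.
\]
For $n>N$, we have $\|Ck_n\|_{(n)}\le s_n\|h_N\|\le2^{N-n}\|b\|_{(N)}$. Consequently,
\[
\|\Gamma R^th_N-\mathbf b\|^2\le c\,\varepsilon_N^2+2\sum_{n>N}\varepsilon_n^2\longrightarrow0.
\]
By \eqref{ind:equiv}, $R^th_N$ converges to a vector $\xi$ with $J\xi=0$ and $\Gamma\xi=\mathbf b$.
\end{proof}

Let $0<\delta<1$ and $t=1-\delta$. Suppose that $X^*X\le c^2R^2$ and $XX^*\le c^2R^2$. Then there is a unique bounded operator $\widehat X$ such that
\[
X=R^\delta\widehat XR^t,\qquad\text{and}\qquad\|\widehat X\|\le c.
\]
This is the Heinz inequality. It follows from the polar decomposition $X=|X^*|^\delta V|X|^t$ and the operator monotonicity of powers. By \eqref{pot:D} and \eqref{pot:R}, it applies to $X=(T-z)^*$ with $c=2$. We write $W_\delta(z)$ for the resulting operator:
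\begin{equation}\label{ind:W}
(T-z)^*=R^\delta W_\delta(z)R^t.
\end{equation}

\begin{theorem}\label{ind:formula}
Let $z$ be regular. If $\delta\ne a_j^+$ and $1-\delta\ne a_j^-$ for all $j$, then $W_\delta(z)$ is Fredholm and
\[
\ind W_\delta(z)=\#\{j:a_j^+>\delta\}-\#\{j:a_j^->1-\delta\}.
\]
In particular, the index is nonincreasing in $\delta$, and
\[
\int_0^1\ind W_\delta(z)\,d\delta=g_S(z).
\]
\end{theorem}

\begin{proof}
Lemma~\ref{ind:J} gives Fredholm surjections $J_+:H\to(\ker Z^*)^\perp$ and $J_-:H\to(\ker Z)^\perp$ with $J_+R^t=|Z^*|^t$ and $J_-R^\delta=|Z|^\delta$. Their indices are the two cardinalities in the statement. Write $Z^*=|Z|^\delta V|Z^*|^t$, where $V:(\ker Z^*)^\perp\to(\ker Z)^\perp$ is unitary. Then $\widehat{Z^*}=J_-^*VJ_+$ is Fredholm with the stated index.

By \eqref{pot:D}, $\|\widehat{K^*}-\widehat{K_n^*}\|\le1/n$. Each $\widehat{K_n^*}$ has finite rank, because $R$ is injective and has dense range. Hence $W_\delta(z)-\widehat{Z^*}=\widehat{K^*}$ is compact. The integral formula follows from \eqref{ind:sum}.
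\end{proof}

We next turn the kernels of these operators into an intertwiner. We write $|\cdot|$ for the norm of $\C^d$.

\begin{proposition}\label{ind:Y}
Suppose that $g_S>0$ on a set of positive area. Then there are a bounded Borel set $E$ of positive area, an integer $d\ge1$, a compact operator $Y:H\to L^2(E,m_2;\C^d)$, a weakly dense subalgebra $\mathcal A$ of $\{T\}'$, and a constant $M$, with the following properties.
\begin{enumerate}
\item $YT=zY$, and $\sum_j|Ye_j(z)|^2>0$ almost everywhere on $E$.
\item For each $X\in\mathcal A$ there is a bounded measurable matrix function $\pi_X$ on $E$ with $YX=\pi_XY$.
\item For each $d\times d$ matrix $a$ with $\|a\|\le1$, there is $X\in\mathcal A$ with $\|X\|\le M$ and $\|\pi_X(z)-a\|\le1/20$ on $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem~\ref{ind:formula} and Fubini's theorem, there are $\delta\in(0,1)$ and a bounded set $E$ of positive area on which $W=W_\delta(z)$ is Fredholm of positive index. We shall repeatedly replace $E$ by a Borel subset of positive area.

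The operator $W$ is the strong limit of $(R^\delta+\varepsilon)^{-1}(T-z)^*(R^t+\varepsilon)^{-1}$ as $\varepsilon\to0^+$. The projection onto its kernel is the strong limit of $(I+nW^*W)^{-1}$. Both are therefore Borel in $z$. We may assume that $\ker W$ has constant dimension $d\ge1$ and a Borel orthonormal basis $\xi_1(z),\ldots,\xi_d(z)$. Set
\[
Y_zh=\bigl(\langle R_z^{-t}h,\xi_i(z)\rangle\bigr)_{i=1}^d\qquad(h\in\ran R_z^t).
\]
By Lemma~\ref{pot:consequences}(1), $Yh(z)=Y_zh$ defines a bounded operator. Taking adjoints in \eqref{ind:W} gives $Y_z(T-z)=0$.

\smallskip
\noindent\textbf{Step 1.} \emph{The operator $Y$ is compact.} For a unit vector $\xi\in\ker W$, put $k_\varepsilon=R^{-t}\mathbf1_{[\varepsilon,\infty)}(R)\xi$. Then $\|k_\varepsilon\|\le\varepsilon^{-t}$, and for $t<t'<1$,
\[
|\langle R^{-t}h,\xi\rangle-\langle h,k_\varepsilon\rangle|\le\varepsilon^{t'-t}\|R^{-t'}h\|.
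\]
By Lemma~\ref{pot:consequences}(1), $Y$ is a norm limit of Hilbert--Schmidt operators.

\smallskip
\noindent\textbf{Step 2.} \emph{The vectors $Y_zC_+e_j$ span $\C^d$.} By \eqref{pot:D} and \eqref{pot:R}, there are contractions $L_0,L_1,L_2$ with
\[
Z=RL_0,\quad C_+=RL_1,\quad K=C_+L_2,\quad L_0L_0^*+L_1L_1^*=I.
\]
Then $T-z=RL$, where $L=L_0+L_1L_2$, and \eqref{ind:W} gives $R^\delta W=L^*R^\delta$. Suppose that $\xi\in\ker W$ is orthogonal to every $R^{-t}C_+e_j$. Then $L_1^*R^\delta\xi=0=L^*R^\delta\xi$. It follows that $L_0^*R^\delta\xi=0$, and hence $\xi=0$.

\smallskip
\noindent\textbf{Step 3.} \emph{If $X\in\{T\}'$, both $h$ and $Xh$ lie in $\ran R^t$, and $Y_zh=0$, then $Y_zXh=0$.} Let $\xi$ and $k_\varepsilon$ be as in Step~1. Since $L^*R^\delta\xi=0$,
\[
\|(T-z)^*k_\varepsilon\|=\|L^*R^\delta\mathbf1_{[0,\varepsilon)}(R)\xi\|=o(\varepsilon^\delta).
\]
Put $v_\varepsilon=(T-z)^*X^*k_\varepsilon$. Then $\|v_\varepsilon\|=o(\varepsilon^\delta)$, because $X$ commutes with $T$. Also $\|R^{-1}v_\varepsilon\|\le2\|X\|\varepsilon^{-t}$, because $|T-z|^2\le4R^2$. Thus
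\[
\|WR^tX^*k_\varepsilon\|=\|R^{-\delta}v_\varepsilon\|
\le\|v_\varepsilon\|^t\|R^{-1}v_\varepsilon\|^\delta\longrightarrow0.
\]
Since $W$ has closed range and $Y_zh=0$, we have $R^{-t}h=W^*\eta$ for some $\eta$. Therefore
\[
\langle R^{-t}Xh,\xi\rangle=\lim_{\varepsilon\to0^+}\langle Xh,k_\varepsilon\rangle
=\lim_{\varepsilon\to0^+}\langle\eta,WR^tX^*k_\varepsilon\rangle=0.
\]

\smallskip
\noindent\textbf{Step 4.} Let $\mathcal G\subset\{T\}'$ be a countable multiplicative semigroup, containing $I$ and $T$, whose span $\mathcal A$ is dense in the weak operator topology. Let $\mathcal D$ be the span of the vectors $XC_+e_j$ with $X\in\mathcal G$. It is dense in $H$, and we may assume that $\mathcal D\subset\ran R_z^t$ for all $z\in E$.

By Steps 2 and 3, the rule $\pi_X(z)Y_zh=Y_zXh$, for $h\in\mathcal D$, defines a unital representation of $\mathcal A$ on $\C^d$. After shrinking $E$, there are $d$ fixed vectors of $\mathcal D$ whose images under each $Y_z$ form a basis. Hence $\pi_X$ is measurable. By density, $YXh=\pi_XYh$ almost everywhere for each $h\in H$.

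We now pass to an irreducible quotient. Let $d'<d$ be the largest integer such that the representation has an invariant subspace of dimension $d'$ for all $z$ in a set of positive area. The pairs $(z,P)$, with $P$ the projection onto such a subspace, form a Borel set. By the Jankov--von Neumann theorem \cite[Theorem~18.1]{Kechris}, we can select $P(z)$ measurably. Replace $Y_z$ by $(I-P(z))Y_z$, written in a measurable orthonormal basis, and replace $d$ by $d-d'$. The new $Y$ is compact and satisfies (1), and the new representations are irreducible almost everywhere.

By Burnside's theorem, these representations are onto the full matrix algebra. So for almost every $z$ there are combinations $X_{ij}$ of elements of $\mathcal G$, with coefficients in $\mathbb Q+i\mathbb Q$, such that $\pi_{X_{ij}}(z)$ is within $1/(20d^2)$ of the $(i,j)$ matrix unit. One choice works on a set of positive area, and $X=\sum a_{ij}X_{ij}$ gives (3). Finally, remove from $E$ countably many sets of small total area so that $\pi_X$ is bounded for every $X\in\mathcal G$. This gives (2).
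\end{proof}

\section{From compact intertwiners to hyperinvariant subspaces}\label{sec:zeros}

In this section, $T$ is any operator for which there are $E,d,Y,\mathcal A,M$ as in Proposition~\ref{ind:Y}. We seek a nonzero vector $h$ such that $Yh$ vanishes, in a limiting sense, on the support of a nonzero functional. The iteration is of Brown's type \cite{Brown1978}. The idea of correcting the vector and the functional together at random is due, in the scalar case, to \cite{ACZ}. In the next two lemmas we assume that
\begin{equation}\label{zero:infinite}
\sum_j|Ye_j(z)|^2=\infty\quad\text{for almost every }z\in E.
\end{equation}

\begin{lemma}\label{zero:peak}
There is a constant $M_1$, depending only on $d$, with the following property. Let $\Omega\subset E$ have positive area, let $b\in\C^d$ be a unit vector, and let $\eta>0$. Then there are a set $A\subset\Omega$ of positive area, a vector $u\in H$ and a number $\rho>0$ such that
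\begin{enumerate}
\item $|Yu-b|\le1/6$ on $A$;
\item $\|u\|\le M\rho$ and $\|Yu\|_{L^2}\le\eta\rho$;
\item $\int_A|Yv|\,dm_2\le M_1\rho^{-1}m_2(A)\|v\|$ for every $v\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, choose $n$ with $\|Y|_{V_n}\|\le\eta/2$. After shrinking $\Omega$, there is $\kappa>0$ with $\sum_{j\le n}|Ye_j|^2\le\kappa^2$ on $\Omega$. By \eqref{zero:infinite}, the supremum of $|Yv(z)|$ over the normalized finite rational combinations $v$ of $e_{n+1},e_{n+2},\ldots$ is infinite almost everywhere. Shrinking $\Omega$ again, we find a unit vector $v\in V_n$ with $|Yv|>\kappa$ on $\Omega$.

Let $\nu$ be normalized area on $\Omega$, and set
\[
\omega=\sup\bigl\{r\,\nu(|Yv|>r)^{1/2}:r>0,\ v\in V_n,\ \|v\|=1\bigr\}.
\]
Then $\kappa\le\omega<\infty$. Choose a unit vector $v_0\in V_n$ and $r>0$ with $\nu(|Yv_0|>r)\ge\omega^2/(2r^2)$. Since $\nu(|Yv_0|>2r)\le\omega^2/(4r^2)$, we have
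\[
\nu(r<|Yv_0|\le2r)\ge\omega^2/(4r^2).
\]
Cover $\{x\in\C^d:1\le|x|\le2\}$ by $c_d$ balls of radius $1/20$ with centers in that set. For one center $x$, the set $A=\{z\in\Omega:|r^{-1}Yv_0(z)-x|\le1/20\}$ satisfies $\nu(A)\ge\omega^2/(4c_dr^2)$.

Choose a matrix $a$ with $ax=b$ and $\|a\|\le1$, and take $X$ from Proposition~\ref{ind:Y}(3). Set $\rho=1/r$ and $u=\rho Xv_0$. Then (2) holds, and $|Yu-b|\le\frac1{20}(2+\frac1{20})+\frac1{20}<\frac16$ on $A$.

For a unit vector $v\in V_n$,
\[
\int_A|Yv|\,d\nu\le\int_0^\infty\min(\nu(A),\omega^2/s^2)\,ds=2\omega\,\nu(A)^{1/2}.
\]
For a unit vector $v\perp V_n$, the integral is at most $\kappa\nu(A)\le\omega\nu(A)^{1/2}$. Since $3\omega\nu(A)^{-1/2}\le6\sqrt{c_d}\,r$, (3) holds with $M_1=6\sqrt{c_d}$.
\end{proof}

\begin{lemma}\label{zero:step}
There is a constant $M_2$ with the following property. Suppose that $h\in H$, $\psi\in L^2(E;\C^d)$ and $\int|Yh||\psi|\,dm_2<\varepsilon$. Then there are $h'\in H$ and $\psi'\in L^2(E;\C^d)$ such that
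\[
\|h'-h\|+\|Y^*(\psi'-\psi)\|\le M_2\sqrt\varepsilon,\qquad
\int|Yh'||\psi'|\,dm_2<\tfrac23\varepsilon.
\]
\end{lemma}

\begin{proof}
After an arbitrarily small change in $L^2$, we may assume that $\psi$ is simple. Put $f=Yh$, and choose $\eta>0$ with $2\eta\|\psi\|_{L^2}\le\sqrt\varepsilon/100$.

Every subset of $\{f\ne0,\ \psi\ne0\}$ of positive area contains a set of positive area on which $\psi$ is constant and $|f-cb|\le c/12$, for some $c>0$ and some unit vector $b$. By Lemma~\ref{zero:peak} and exhaustion, almost all of $\{f\ne0,\ \psi\ne0\}$ is therefore a countable disjoint union of sets $A_i$ with the following properties. On $A_i$ we have $\psi=\psi_i$ and $|f-c_ib_i|\le c_i/12$. Moreover, Lemma~\ref{zero:peak}(1)--(3) hold for $A_i$ and $b_i$, with some $u_i$ and $\rho_i$, and with parameter
\[
\eta_i=\min\bigl\{\eta,\ \tfrac12(c_i/|\psi_i|)^{1/2}\bigr\}.
\]
Keep only finitely many of these sets, enough that $\int_{E_0}|f||\psi|\,dm_2\le\varepsilon/100$ on the complement $E_0$ of their union. Set
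\[
\varepsilon_i=c_i|\psi_i|m_2(A_i),\qquad p_i=\varepsilon_i/(c_i\rho_i)^2.
\]
Then $\sum\varepsilon_i\le\frac{12}{11}\varepsilon$. By Lemma~\ref{zero:peak}(1) and (2), $m_2(A_i)\le2\eta_i^2\rho_i^2$, and so $p_i\le1/2$.

Let $\xi_i$ be independent random variables which take each of the values $\pm1$ with probability $p_i$ and are zero otherwise. Define
\[
h'=h-\sum_i\xi_ic_iu_i,\qquad
\psi'=\mathbf1_{E_0}\psi+\sum_ip_i^{-1}\mathbf1_{\{\xi_i=1\}}\mathbf1_{A_i}\psi_i.
\]
Both $h'-h$ and $\psi'-\psi$ are sums of independent terms of mean zero. By Lemma~\ref{zero:peak}(3), $\|Y^*(\mathbf1_{A_i}\psi_i)\|\le M_1\varepsilon_i/(c_i\rho_i)$. Hence
\[
\mathbb E\|h'-h\|^2\le2M^2\sum\varepsilon_i,\qquad
\mathbb E\|Y^*(\psi'-\psi)\|^2\le M_1^2\sum\varepsilon_i.
\]

Put $\phi=(2\sum_jp_jc_j^2|Yu_j|^2)^{1/2}$. Then $\|\phi\|_{L^2}^2\le2\eta^2\sum\varepsilon_j\le4\eta^2\varepsilon$. On $A_i$, independence gives
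\[
\mathbb E\bigl(|Yh'||\psi'|\bigr)=|\psi_i|\,\mathbb E\bigl(|Yh'|\bigm|\xi_i=1\bigr)
\le|\psi_i|\bigl(|f-c_iYu_i|+\phi\bigr),
\]
and $|f-c_iYu_i|\le c_i/4$ there. On $E_0$, the same expectation is at most $|\psi|(|f|+\phi)$. Therefore
\[
\mathbb E\int|Yh'||\psi'|\,dm_2\le\frac14\sum\varepsilon_i+\frac\varepsilon{100}+\|\psi\|_{L^2}\|\phi\|_{L^2}<\frac\varepsilon3.
\]
By Markov's inequality, the integral is less than $2\varepsilon/3$ with probability greater than $1/2$. The norm bound holds with probability at least $1/2$, for a constant $M_2$ depending only on $M$ and $M_1$. Some outcome satisfies both.
\end{proof}

\begin{proposition}\label{zero:hyper}
If $T$ admits $E,d,Y,\mathcal A,M$ as in Proposition~\ref{ind:Y}, then $T$ has a nontrivial hyperinvariant subspace.
\end{proposition}

\begin{proof}
Since $Y\ne0$, $YT=zY$ and area has no atoms, $T$ is not scalar.

Suppose first that \eqref{zero:infinite} fails. On a set of positive area, $\Lambda_ze_j=Ye_j(z)$ defines a nonzero bounded operator $\Lambda_z:H\to\C^d$. For each $h$, we have $Yh(z)=\Lambda_zh$ almost everywhere on that set. Applying this to the vectors $Te_j$, we find $z$ with $\Lambda_z(T-z)=0$. Then $\overline{\ran(T-z)}$ is a nontrivial hyperinvariant subspace.

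Now assume \eqref{zero:infinite}. Fix $\varepsilon>0$ with $6M_2\sqrt\varepsilon<1$, and choose $\psi_0$ with $\|Y^*\psi_0\|=1$. Since $Y$ is compact, there is a unit vector $h_0$ with $\int|Yh_0||\psi_0|\,dm_2<\varepsilon$. Repeated use of Lemma~\ref{zero:step} gives $h_n$ and $\psi_n$ with
\[
\int|Yh_n||\psi_n|\,dm_2<(2/3)^n\varepsilon.
\]
Since $\sum_n(2/3)^{n/2}<6$, we have $h_n\to h\ne0$ and $Y^*\psi_n\to y\ne0$. For $X\in\mathcal A$,
\[
\langle Xh,y\rangle=\lim_{n\to\infty}\int_E\langle\pi_XYh_n,\psi_n\rangle\,dm_2=0.
\]
By weak density, $y$ is orthogonal to the nonzero hyperinvariant subspace $\overline{\{T\}'h}$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{main:hyper}]
If $g_S>0$ on a set of positive area, apply Propositions~\ref{ind:Y} and~\ref{zero:hyper}. Otherwise apply them to $S^*+K^*$, using $g_{S^*}(z)=-g_S(\bar z)$, and take the orthogonal complement.
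\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:invariant}\textup{(1)} and Corollary~\ref{main:para}]
The first statement is contained in the second, with $f(z)=z$. We may assume that $T$ has a cyclic vector $x$. Let $P=P_n$ be the projection onto the span of $x,\ldots,T^{n-1}x$, and let $Q=I-P$. Then $P_n\uparrow I$.

For $\zeta\notin\sigma(T)$ and $\deg p<n$, we have $Q(\zeta-T)^{-1}p(T)x=p(\zeta)Q(\zeta-T)^{-1}x$. Thus $Q(\zeta-T)^{-1}P$ has rank at most one, and the Cauchy formula gives $\|Qf(T)P\|_1\le c$ for all $n$. For every operator $S$,
\begin{equation}\label{pf:BS}
\tr P[S^*,S]P=\|QSP\|_2^2-\|PSQ\|_2^2\le\|QSP\|_2^2.
\end{equation}
This is the basis of Voiculescu's proof \cite{Voi80} of the Berger--Shaw theorem.

Let $A$ be hyponormal and not normal, and let $K\in S_2(H)$. By \eqref{pf:BS}, $0<\tr[A^*,A]\le(c+\|K\|_2)^2$. Theorem~\ref{main:hyper} gives a nontrivial hyperinvariant subspace for $f(T)$, and this subspace is invariant for $T$.

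Now let $A$ be paranormal and $K\in S_1(H)$. We use the reduction of \cite[Lemma~2]{ACZ}. The polynomial $A^{*2}A^2-2rA^*A+r^2$ is positive semidefinite for real $r$. By the operator Fej\'er--Riesz theorem \cite[Chapter~6]{RR}, it equals $(X_0-rX_1)^*(X_0-rX_1)$ for some operators $X_0,X_1$. Comparing coefficients gives a contraction $V$ with $\operatorname{Re}(VA^2)=A^*A$. Set $S=(VA)^*$ and $K_0=S-A$. Then $\operatorname{Re}(K_0^*A)=0$, so
\[
S^*S=A^*A+K_0^*K_0\ge SS^*+K_0^*K_0.
\]
By \eqref{pf:BS},
\[
\begin{aligned}
\tr P\bigl([S^*,S]-K_0^*K_0\bigr)P+\|PK_0P\|_2^2
&\le\|QSP\|_2^2-\|QK_0P\|_2^2\\
&\le\|QAP\|_1^2+2\|K_0\|\|QAP\|_1.
\end{aligned}
\]
Since $\|QAP\|_1\le c+\|K\|_1$, it follows that $K_0\in S_2(H)$ and $[S^*,S]\in S_1(H)$. If $[S^*,S]\ne0$, apply Theorem~\ref{main:hyper} to $f(T)=S+(K-K_0)$. Otherwise $K_0=0$, and $f(T)$ is a trace-class perturbation of a normal operator. In that case $T$ is intransitive by \cite[Theorem~3.2]{JJW}, which for $f(z)=z$ is the theorem of \cite{GJWZ}.
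\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:integer}]
Let $T=S\oplus S'=N+K$, with $N$ normal and $K$ Hilbert--Schmidt. Choose $D_0$ satisfying \eqref{pot:D} and $D_0\ge|[T^*,T]|$. A positive block matrix of order two is dominated by twice its diagonal, so we may take $D_0$ block diagonal.

Apply Section~\ref{sec:index}, with this $D_0$, to the two decompositions $T=T+0$ and $T=N+K$. Each of the two operators $R_z^2$ is at most a constant multiple of the other. By operator monotonicity, the same is true of their fractional powers. Hence the two operators $W_\delta(z)$ differ by invertible factors and have the same index.

Consider the second decomposition. Since $(I-CFC)^{-1}=I+C(|N-z|^2+s^2)^{-1}C$, the Cauchy--Schwarz inequality gives
\[
d_{j,n}^{-2}\le1+\langle(|N-z|^2+s_n^2)^{-1}Ce_j,Ce_j\rangle.
\]
By the spectral theorem, the integral of the right side over a disk is $O(n)$. Thus $\sum_nn^{-3}d_{j,n}^{-2}<\infty$ almost everywhere, and \eqref{ind:ratio} forces $a_j^\pm=0$. So the index is zero.

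For the first decomposition, $W_\delta(z)$ is the direct sum of the operators associated with $S$ and $S'$. For almost every $z$, and outside a countable set of $\delta$, their indices are nonincreasing functions of $\delta$ with sum zero. Each is therefore constant. By Theorem~\ref{ind:formula}, $g_S(z)$ is an integer.
\end{proof}

We turn to the normal case. For a matrix $X$ with eigenvalues $z_j$, let
\[
\Phi(X)=\|X\|_2^2-\sum_j|z_j|^2.
\]
This is the square of Henrici's departure from normality \cite{Henrici}. In any Schur form $X=\Lambda+Q$, with $\Lambda$ diagonal and $Q$ strictly upper triangular, we have $\Phi(X)=\|Q\|_2^2$. The use of a generic perturbation to obtain spectral subspaces is in the spirit of \cite{HS}.

Let $N$ be normal and $K\in S_2(H)$. Choose simple functions $\phi_n$ with $|\phi_n(z)-z|\le1/n$ on $\sigma(N)$, and set $N_n=\phi_n(N)$. Let $P_n$ be the projection onto a finite-dimensional reducing subspace for $N_n$ which contains $e_1,\ldots,e_n$. Let $T_n(\lambda)$ be the compression of $N_n+\lambda K$ to $\ran P_n$.

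\begin{lemma}\label{nor:polar}
The set $\mathcal P=\{\lambda:\Phi(T_n(\lambda))\to\infty\}$ has logarithmic capacity zero.
\end{lemma}

\begin{proof}
The eigenvalues of $T_n(\lambda)$ are continuous in $\lambda$, and are locally holomorphic outside a finite set. Hence the sum of their squared moduli is subharmonic. On the disk $|\lambda|<\rho$, the functions
\[
v_n(\lambda)=\Phi(T_n(\lambda))+(\rho^2-|\lambda|^2)\|P_nKP_n\|_2^2
\]
are therefore nonnegative and superharmonic. Since $T_n(0)$ is normal, $v_n(0)\le\rho^2\|K\|_2^2$.

Suppose that $\mathcal P$ contains a compact subset of this disk of positive capacity, and let $\tau$ be its equilibrium measure. Let $\Gamma$ be the Green function of the disk. The Green potential of $\tau$ is bounded, so by the maximum principle it is at most a constant multiple of $\Gamma(0,\cdot)$. The Riesz decomposition and Harnack's inequality now give $\int v_n\,d\tau\le c\,v_n(0)$, with $c$ independent of $n$. This contradicts Fatou's lemma.
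\end{proof}

For $a\in\C$ and $r>0$, set
\[
X_T(a,r)=\Bigl\{x\in H:\sup_{k\ge0}r^{-k}\|(T-a)^kx\|<\infty\Bigr\}.
\]

\begin{lemma}\label{nor:local}
Let $\lambda\notin\mathcal P$ and $T=N+\lambda K$. For every $a\in\sigma_{\mathrm e}(N)$ and $r>0$, the spaces $X_T(a,3r)$ and $X_{T^*}(\bar a,3r)$ are infinite-dimensional.
\end{lemma}

\begin{proof}
Since $\Phi(X^*)=\Phi(X)$, it suffices to treat $T$. Pass to a subsequence along which $\Phi(T_n)\le\beta^2$, where $T_n=T_n(\lambda)$. Choose a Schur form $T_n=\Lambda_n+Q_n$ in which the eigenvalues in $B(a,2r)$ come first. Let $\Pi_n$ be the projection onto the corresponding invariant subspace.

If a strictly upper triangular matrix $Q$ has row norms $q_i$, then repeated use of the Cauchy--Schwarz inequality gives the known bound \cite{Gil}
\[
\|Q^j\|^2\le\sum_{i_1<\cdots<i_j}q_{i_1}^2\cdots q_{i_j}^2\le\|Q\|_2^{2j}/j!.
\]
On $\ran\Pi_n$, the matrix of $T_n-a$ is dominated entrywise by $2rI+Q$, where $Q$ consists of the moduli of the entries of $Q_n$. Hence
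\[
\|(T_n-a)^k\Pi_n\|\le\sum_{j=0}^k\binom kj(2r)^{k-j}\frac{\beta^j}{\sqrt{j!}}\le c\,(3r)^k,
\qquad c=\sup_j\frac{(\beta/r)^j}{\sqrt{j!}}.
\]
Let $\Pi\ge0$ be a weak cluster point of the $\Pi_n$. Since $T_n^*P_n\to T^*$ strongly, we have $\|(T-a)^k\Pi\|\le c(3r)^k$. Thus $\ran\Pi\subset X_T(a,3r)$.

Put $E_n=P_n\mathbf1_{B(a,r)}(N_n)$ and $G_n=(P_n-\Pi_n)E_n$. Then
\[
(\Lambda_n-a)G_n-G_n(N_n-a)=(P_n-\Pi_n)(\lambda K-Q_n)E_n.
\]
The left side has Hilbert--Schmidt norm at least $2r\|G_n\|_2-r\|G_n\|_2$. Therefore $\|G_n\|_2\le c':=(|\lambda|\|K\|_2+\beta)/r$.

Since $a\in\sigma_{\mathrm e}(N)$, the range of $\mathbf1_{B(a,r/2)}(N)$ contains an infinite orthonormal sequence $(x_i)$. For large $n$ we have $E_nx_i=P_nx_i$, and so
\[
\langle(I-\Pi_n)x_i,x_i\rangle=\|(I-P_n)x_i\|^2+\|G_nx_i\|^2.
\]
It follows that $\sum_i\langle(I-\Pi)x_i,x_i\rangle\le c'^2$. Hence $\Pi$ has infinite trace, and therefore infinite rank.
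\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:invariant}\textup{(2)}]
Write $N=S$, and let $T=N+\lambda K$ with $\lambda\notin\mathcal P$. If $\sigma_{\mathrm e}(N)$ is a single point, then $T$ is a scalar plus a compact operator, and is intransitive by \cite{AS}. Otherwise choose distinct $a,b\in\sigma_{\mathrm e}(N)$ and $r>0$ with $6r<|a-b|$. For $x\in X_T(a,3r)$ and $y\in X_{T^*}(\bar b,3r)$, the binomial theorem gives
\[
|b-a|^k|\langle x,y\rangle|=\bigl|\bigl\langle((T-a)-(T-b))^kx,y\bigr\rangle\bigr|=O((6r)^k).
\]
Hence $x\perp y$. The space $X_T(a,3r)$ is invariant under $\{T\}'$. By Lemma~\ref{nor:local}, its closure is a hyperinvariant half-space.
\end{proof}

Finally, we show what can happen at an exceptional value. For $K\in S_1(H)$ and a disk $U$ which meets $\sigma(N)$ in positive analytic capacity, \cite[Proposition~4.4]{GJWZ} gives $x\ne0$ with $\|p(N+K)x\|\le c\sup_U|p|$ for all polynomials $p$. This fails in every larger Schatten class.

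\begin{proposition}\label{ex:local}
There are a normal operator $N$, whose essential spectrum is the unit circle, and $K\in\bigcap_{p>1}S_p(H)$ with the following property. For $T=N+K$, for $T'\in\{T,T^*\}$, and for all $x\ne0$ and $a\in\C$,
\begin{equation}\label{ex:growth}
\limsup_{k\to\infty}\|(T'-a)^kx\|^{1/k}\ge1+|a|.
\end{equation}
\end{proposition}

\begin{proof}
On $\ell^2(\mathbb Z)$, let $Te_n=w_ne_{n+1}$. Put $\delta_j=(-1/2)^j$. We shall choose integer intervals $I_j=[\alpha_j,\beta_j)$, $j\ge1$, with $\beta_0=0$, $\alpha_j>\beta_{j-1}+2^{j+1}$ and $\beta_j>\alpha_j+2^j$. Set $w_n=e^{\pm\delta_j}$ for $n\in\pm I_j$, and $w_n=1$ elsewhere. Fix a dense sequence $(a_i)$ in $\C$.

Suppose that $\alpha_j$ and the earlier intervals are chosen, and let $T_j$ be the shift obtained by taking $\beta_j=\infty$. Let $T_j'=T_j$ for even $j$ and $T_j'=T_j^*$ for odd $j$. Then $T_j'$ is unitarily equivalent to multiplication by $z$ on a space of Laurent series with weights comparable to $e^{|\delta_j||n|}$. These series are holomorphic near the unit circle, and evaluation at each point of the circle is bounded. A nonzero series has finitely many zeros on the circle, so $T_j'$ satisfies \eqref{ex:growth}.

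Let $\mathcal K_j=\{x:\|x\|\le1,\ \max_{|n|\le j}|x_n|\ge1/j\}$, and let $P_l$ be the projection onto the coordinates $|n|\le l$. For $x\in\mathcal K_j$ and $i\le j$, there are $k\ge j$ and $l$ with
\[
\|P_l(T_j'-a_i)^kx\|>(1+|a_i|-1/j)^k.
\]
This condition is weakly open in $x$, and $\mathcal K_j$ is weakly compact. So finitely many pairs $(k,l)$ suffice, and they involve only finitely many weights. Choose $\beta_j$ so large that these weights are retained in $T$. The final shift then satisfies \eqref{ex:growth} for every $a_i$. By the binomial theorem, the left side of \eqref{ex:growth} is $1$-Lipschitz in $a$, so \eqref{ex:growth} holds for all $a$.

To find $N$ we use Berg's gradual exchange \cite{Berg}. Write $T=U(I+\sum_J(w_J-1)P_J)$. Here $U$ is the bilateral shift, $J$ runs over the intervals $\pm I_j$, $w_J$ is the weight on $J$, and $P_J$ is the coordinate projection. For $J=[\alpha,\beta)=\pm I_j$, put $l=2^j$. Let $\Theta$ rotate each plane spanned by $e_{\alpha+i}$ and $e_{\beta+i}$, $0\le i<l$, through the angle $\pi/(2l)$. Do this for every $J$, and let $\Theta$ fix the other basis vectors. Up to sign, the unitary $U\Theta$ cyclically permutes the vectors
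\[
-\sin\tfrac{\pi i}{2l}\,e_{\alpha+i}+\cos\tfrac{\pi i}{2l}\,e_{\beta+i}\quad(0\le i<l),
\qquad e_{\alpha+l},\ldots,e_{\beta-1}.
\]
The projection $P_J'$ onto their span commutes with $U\Theta$. Hence $N=U\Theta(I+\sum_J(w_J-1)P_J')$ is normal. The part of $\Theta-I$ belonging to $J$, and the operator $(w_J-1)(P_J'-P_J)$, both have rank at most $2^{j+1}$ and norm $O(2^{-j})$. Their $S_p$-norms are summable for each $p>1$. Thus $K=T-N$ lies in every such $S_p$, and $\sigma_{\mathrm e}(N)=\sigma_{\mathrm e}(U)$ is the unit circle.
\end{proof}

The operator just constructed is a weighted shift, so it is intransitive. It limits the method of local spectral vectors, but it is not a counterexample to Problem~\ref{intro:problem}.

\end{document}
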